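# Global Boundary Output Feedback Stabilization of Three-Dimensional Rayleigh–Bénard Convection

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper addresses the suppression of convection in a horizontally periodic fluid layer heated from below, modeled by the 3-D Boussinesq equations with no-slip walls. The inputs are finitely many Fourier coefficients of the temperature of the lower plate, including its mean. The outputs are the same coefficients of the heat flux through that plate. For every Rayleigh number and every Prandtl number $\nu$, we construct a smooth, time-invariant, finite-dimensional controller with bounded inputs that makes the conduction state globally exponentially stable. The estimate holds for all Leray–Hopf weak solutions and for any decay rate below $\pi^2\min(1,\nu)$. No larger rate is possible when $\nu\le1$. We first design a modal observer-based controller that tracks slowly varying conduction states. We then make the design global by adding one scalar state, which detects convection through the mean heat flux.

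**Keywords:** Rayleigh–Bénard convection, Boussinesq equations, Global stabilization, Output feedback, Finite-dimensional controller

## 1 Introduction

A fluid layer heated from below starts to move when the Rayleigh number exceeds a critical value. Preventing this motion by feedback on the heating is a classical problem of flow control. It has been studied through linear stability analysis [21], experiments [7], LQG synthesis [14], and nonlinear simulations [15,16]. Stabilization theorems for the nonlinear Boussinesq equations are available for small initial perturbations, with state feedback acting on the velocity as well as on the temperature [1,11,19]. Recently, Krstic and Lavretsky [10] stabilized the conduction state at every Rayleigh and Prandtl number, with any decay rate. Their design is based on the linearized model, uses the full state, and actuates the tangential velocity, the normal velocity, and the temperature of one plate. For large data, there are open-loop controllability results with velocity and temperature controls [2], or with an interior heat source on the 2-D torus [13].

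We ask whether a feedback can bring an *arbitrary* convecting flow back to the conduction state, at an *arbitrary* Rayleigh number. To the best of our knowledge this was open even for planar flows with full-state feedback. We answer positively in three dimensions, with a finite-dimensional controller that only heats one plate and only measures the heat flux through it. Three obstacles arise. The velocity is neither actuated nor measured. A design based on the linearization gives no information on large flows. Finally, 3-D flows are not known to remain smooth, so the argument must apply to weak solutions.

Our starting point is an idea introduced by Lhachemi and Prieur [12] for 1-D reaction-diffusion equations with an input nonlinearity, building on [9,20]. The observer estimates the modes of the original, non-homogeneous problem. The lifting of the boundary data serves only to reconstruct the output and to estimate the residual modes. The time derivative of the input is then a known function of the closed-loop state, with a bound independent of the observer dimension, and is not used as a command. Here this allows us to saturate and schedule the plate temperature.

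Our first objective is to use this idea to track slowly varying conduction states. This requires showing that every unstable mode can be reached and seen through the temperature of one plate. We do so by counting zeros, in the tradition of Pólya [17] and of Yudovich's use of oscillation theory in convection [23]. Our second objective is to make the design global. A leaky integrator lowers the mean heating while convection is detected and restores it afterwards. Slow motion along a path of equilibria comes from Coron and Trélat [4], scheduling on the Rayleigh number was explored numerically in [16], and local and global output feedbacks were united by hybrid logic in [18]. Our controller needs neither a clock nor a switching logic, because the heat transport balance [6] bounds the viscous dissipation by a measured quantity, even for weak solutions.

Section 2 sets the notation. Section 3 contains the local design, and Section 4 the global design with the main result, Theorem 8. Section 5 gives an example and Section 6 concludes.

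## 2 Notation and properties

Let $\mathbb T=\mathbb R^2/(\Gamma_1\mathbb Z\times\Gamma_2\mathbb Z)$ with $\Gamma_1,\Gamma_2>0$, endowed with the normalized Lebesgue measure. Points of $\Omega=\mathbb T\times(0,1)$ are written $(x,z)$, and $e_3$ is the upward unit vector. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Omega)$, and $|\cdot|$ for Euclidean norms. The symbol $\|\cdot\|$ also denotes operator norms. The positive constants $c,C$ may change from line to line. Let $(\psi_j)_{j\ge0}$ be the real trigonometric orthonormal basis of $L^2(\mathbb T)$, with $\psi_0=1$, $-\Delta_x\psi_j=k_j^2\psi_j$, and $0=k_0<k_1\le k_2\le\cdots$.

Let $L^2_{\rm div}$ be the space of divergence-free $L^2$ fields with $v_3=0$ on $\partial\Omega$, and let $\mathbb P$ be the orthogonal projector onto it. For such fields, $v_3$ has zero horizontal mean. On $H=L^2_{\rm div}\times L^2(\Omega)$, for $\nu>0$, define
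$$\mathcal A(v,w)=(-\nu\mathbb P\Delta v,-\Delta w),\qquad D(\mathcal A)=H\cap H^2\cap H^1_0 .$$
This operator is self-adjoint with compact inverse, and $\mathcal A\ge\delta_*:=\pi^2\min(1,\nu)$. We fix an orthonormal eigenbasis $(\phi_n)_{n\ge1}$ whose elements have the form $(v,0)$ or $(0,\sqrt2\,\psi_j\sin l\pi z)$. We denote by $\Pi_N$ the orthogonal projector onto $H_N=\operatorname{span}(\phi_1,\dots,\phi_N)$ and set $\mathcal R_N=\mathrm{Id}-\Pi_N$. The norms $\|\mathcal A^{1/2}f\|$ and $\|\nabla f\|$ are equivalent. For $f=(v,w)\in D(\mathcal A)$, elliptic regularity and the trace inequality give
$$\|v\|_{L^\infty}\le C\|\mathcal Af\|,\qquad \|\partial_zw(\cdot,0)\|_{L^2(\mathbb T)}^2\le C\|\nabla w\|\,\|\Delta w\|. \tag{1}$$

Finally, $\mathrm{Ra}_c>0$ is the largest number such that
$$2\sqrt{\mathrm{Ra}_c}\,\langle w,v_3\rangle\le\|\nabla v\|^2+\|\nabla w\|^2\quad\text{for all }(v,w)\in D(\mathcal A^{1/2}). \tag{2}$$
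It is the classical threshold for the onset of convection [8].

## 3 Design for a slowly varying heating

Let $\mathrm{Ra}>0$ be the Rayleigh number and $\nu>0$ the Prandtl number. Fix $J\ge1$ such that $k_{J+1}^4\ge\mathrm{Ra}$. The plant is
$$\begin{aligned}
&v_t+v\cdot\nabla v+\nabla p=\nu\Delta v+\nu Te_3,\qquad \operatorname{div}v=0,\\
&T_t+v\cdot\nabla T=\Delta T,\\
&v|_{\partial\Omega}=0,\qquad T(t,x,1)=0,\qquad T(t,x,0)=r(t)+\sum_{j=1}^Ju_j(t)\psi_j(x),\\
&q_j(t)=\int_{\mathbb T}\partial_zT(t,x,0)\,\psi_j(x)\,dx,\qquad 0\le j\le J .
\end{aligned}\tag{3}$$
The inputs are $r$ and $u=(u_1,\dots,u_J)$, and the outputs are the $q_j$. The target is the conduction state $v=0$, $T=\mathrm{Ra}\,(1-z)$, which corresponds to $r=\mathrm{Ra}$ and $u=0$.

We fix $\delta\in(0,\delta_*)$ and $0<r_*<\min(\mathrm{Ra},\mathrm{Ra}_c)$, and we set
$$I=[r_*,\mathrm{Ra}],\qquad \delta_r=\delta\,\frac{r-r_*}{\mathrm{Ra}-r_*}.$$
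In this section, $r$ is a given Lipschitz signal with values in $I$.

### 3.1 Spectral reduction

Let $\theta=T-r(1-z)$ and $Z=(v,\theta)$. With the harmonic functions $b_j=\psi_j(x)\sinh(k_j(1-z))/\sinh k_j$, define
$$\mathcal Bu=(0,b\cdot u),\qquad W=(v,w)=Z-\mathcal Bu .$$
Then $W$ vanishes on $\partial\Omega$, and (3) reads
$$\dot Z=-\mathcal AW+\mathcal D_rZ+F, \tag{4}$$
where
$$\mathcal D_r(v,\theta)=(\nu\mathbb P(\theta e_3),\,rv_3),\qquad F=-\big(\mathbb P(v\cdot\nabla v),\ v\cdot\nabla\theta+\dot r(1-z)\big).$$
The operator $\mathcal D_r$ is bounded on $H$, with adjoint $\mathcal D_r^*(v,\theta)=(r\mathbb P(\theta e_3),\nu v_3)$. A solution is called *strong* on a time interval if $W\in L^2(D(\mathcal A))\cap H^1(H)$ on its compact subintervals. In that case $W$ is continuous with values in $D(\mathcal A^{1/2})$.

For $f=(v,w)\in D(\mathcal A)$, let $\mathcal Cf\in\mathbb R^J$ have components $\int_{\mathbb T}\partial_zw(x,0)\psi_j\,dx$, $1\le j\le J$. Green's formula gives $\mathcal C=\mathcal B^*\mathcal A$. Hence the modes $Z_n=\langle Z,\phi_n\rangle$ satisfy
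$$\dot Z_n=-\langle Z,\mathcal A\phi_n\rangle+u\cdot\mathcal C\phi_n+\langle\mathcal D_rZ+F,\phi_n\rangle ,$$
where $\dot u$ does not appear. With $\Lambda=\operatorname{diag}(k_j\coth k_j)$, the controller has access to
$$y=(q_1,\dots,q_J)=\mathcal CW-\Lambda u,\qquad y_0=q_0+r=\int_{\mathbb T}\partial_zw(t,x,0)\,dx .$$
We set $Y=(y_0,y)$.

**Lemma 1.** *Let $r\in I$, and let $f$ be an eigenvector of $\mathcal A-\mathcal D_r$ or of $\mathcal A-\mathcal D_r^*$, with eigenvalue $\mu$. Then $\mu$ is real. If $r=r_*$, then $\mu>0$. If $\mu<\delta_*$, then $\mathcal Cf\ne0$.*

**Proof.** With $(\alpha_1,\alpha_2)=(\nu,r)$ or $(r,\nu)$, the vector $f=(v,\theta)$ solves
$$-\nu\Delta v+\nabla p-\alpha_1\theta e_3=\mu v,\qquad-\Delta\theta-\alpha_2v_3=\mu\theta . \tag{5}$$
This problem is symmetric for the inner product $\alpha_2\langle v,v'\rangle+\alpha_1\langle\theta,\theta'\rangle$, so $\mu$ is real. By (2), its quadratic form is at least
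$$\big(1-\sqrt{r/\mathrm{Ra}_c}\big)\big(\alpha_2\nu\|\nabla v\|^2+\alpha_1\|\nabla\theta\|^2\big).$$
This proves the second claim.

Assume now that $\mu<\delta_*$ and $\mathcal Cf=0$. Each horizontal Fourier component of $f$ solves (5). Choose a nonzero one, still denoted $(v,\theta)$, and let $k$ be the length of its wave vector. Testing (5) gives
$$(\nu k^2+\nu\pi^2-\mu)\|v\|^2\le\alpha_1\|\theta\|\|v_3\|,\qquad (k^2+\pi^2-\mu)\|\theta\|^2\le\alpha_2\|\theta\|\|v_3\| .$$
Thus $\theta\neq0$ and $v_3\neq0$, and the latter forces $k\ne0$. Multiplying the two inequalities gives $k^4<r\le\mathrm{Ra}$, so this component is measured.

Let $\mathsf v(z)$ and $\Theta(z)$ be the vertical profiles of $v_3$ and $\theta$. Eliminating the pressure, we obtain
$$\nu(\partial_z^2-k^2+\mu/\nu)(\partial_z^2-k^2)\mathsf v=\alpha_1k^2\Theta,\qquad(\partial_z^2-k^2+\mu)\Theta=-\alpha_2\mathsf v, \tag{6}$$
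with $\mathsf v=\mathsf v'=\Theta=0$ at $z=0,1$, and $\Theta'(0)=0$. Taking real or imaginary parts, we may assume that the profiles are real and $\mathsf v\not\equiv0$. They are analytic. By (6), neither $\Theta$ nor $(\partial_z^2-k^2)\mathsf v$ vanishes identically.

For an analytic function $g\not\equiv0$, let $\#g$ be its number of zeros in $(0,1)$, counted with multiplicity. If $g$ is not constant and vanishes at $i$ of the two endpoints, Rolle's theorem gives $\#g'\ge\#g+i-1$.

Each second-order factor in (6) has the form $\partial_z^2+\beta$ with $\beta<\pi^2$. The function $\varrho=\cos(\sqrt\beta\,(z-\frac12))$, read as a hyperbolic cosine if $\beta<0$, is positive on $[0,1]$, and
$$g''+\beta g=\varrho^{-1}\big(\varrho^2(g/\varrho)'\big)'.$$
Suppose that $g''+\beta g\not\equiv0$ and that $g$ vanishes to orders at least $o_0,o_1\in\{0,1,2\}$ at the endpoints. Two applications of Rolle's theorem give
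$$\#(g''+\beta g)\ge\#g+o_0+o_1-2 .$$
We apply this to the three factors in turn:
$$\#\big((\partial_z^2-k^2)\mathsf v\big)\ge\#\mathsf v+2,\qquad\#\Theta\ge\#\mathsf v,\qquad\#\mathsf v\ge\#\Theta+1 .$$
The last two inequalities contradict each other. ∎

Set $\mathcal G_r=\mathcal A-\mathcal D_r-\delta_r$. Lemma 1 is a Hautus test for $\mathcal G_r$ and $\mathcal G_r^*$. It yields the following gains, which are constructed in the appendix.

**Lemma 2.** *There exist $N_0\ge1$, $c>0$, symmetric operators $S(r)=\Pi_{N_0}S(r)\Pi_{N_0}$, and linear maps $L(r):\mathbb R^J\to H_{N_0}$, smooth in $r\in I$, such that $L(r_*)=0$ and $Q(r)=\mathcal A+S(r)$ satisfies*
$$\langle Qf,f\rangle\ge c\langle\mathcal Af,f\rangle,\qquad\langle Qf,(\mathcal G_r+L\mathcal C)f\rangle\ge c\|\mathcal Af\|^2 \tag{7}$$
*for all $r\in I$ and $f\in D(\mathcal A)$. The same holds for $\mathcal G_r^*$, with operators denoted $\tilde S,\tilde L,\tilde Q$.*

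### 3.2 Control strategy

Let $K(r)=-\tilde L(r)^*$, so that $K=K\Pi_{N_0}$ and $K(r_*)=0$. Let $N\ge N_0$. Let $\varphi:H_N\to H_N$ be smooth, compactly supported, and equal to the identity near $0$. Given any $\bar u>0$, we choose $\varphi$ with a range so small that
$$\Big\|\sum_{j=1}^J\big(K(r)\varphi(\hat Z)\big)_j\psi_j\Big\|_{L^\infty}\le\bar u\quad\text{for all }r\in I,\ \hat Z\in H_N. \tag{8}$$

The controller has state $\hat Z\in H_N$ and is defined by
$$\begin{aligned}
u&=K(r)\varphi(\hat Z),\qquad \hat W=\hat Z-\Pi_N\mathcal Bu,\\
\mathcal O&=-\mathcal A\hat W+\Pi_N\mathcal D_r\hat Z+L(r)\big(y+\Lambda u-\mathcal C\hat W\big),\\
m&=\|\hat Z\|^2+|Y|^2,\qquad a=\frac m{1+m},\\
\dot{\hat Z}&=(1-a)\,\mathcal O-a\delta\hat Z .
\end{aligned}\tag{9}$$
As in [12], $\hat Z$ estimates the first modes of $Z$, while the output is reconstructed from the lifted estimate $\hat W$. The cutoff $\varphi$ and the factor $1-a$ will keep $u$ and $\dot u$ bounded for arbitrarily large flows. We will use the elementary bounds
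$$\tfrac12\min(1,m)\le a\le\min(1,m,\sqrt m).$$

### 3.3 Model for stability analysis

Define the error
$$E=W-\hat W=Z-\hat Z-\mathcal R_N\mathcal Bu .$$
Its first $N$ modes are the observation errors in the original coordinates, and its remaining modes are those of $W$. In particular, $\hat Z=\Pi_N(Z-E)$. Write $\dot{\hat Z}=\mathcal O+G$ with $G=-a(\mathcal O+\delta\hat Z)$. From (4) and (9),
$$\begin{aligned}
\dot W&=-\mathcal AW+\mathcal D_rZ-\mathcal B\dot u+F,\\
\dot E&=-(\mathcal A-\mathcal D_r+L\mathcal C)E+\Sigma+F-G,\\
\Sigma&=\mathcal R_N\mathcal D_r\hat Z+\mathcal D_r\mathcal R_N\mathcal Bu-\mathcal R_N\mathcal B\dot u .
\end{aligned}\tag{10}$$
We also set
$$D=\|Z\|^2+\|\mathcal AW\|^2+\|\mathcal AE\|^2,\qquad\Upsilon=\|F\|^2+\|G\|^2+\dot r^2(\|Z\|^2+\|E\|^2).$$

Suppose that $\varphi$ is the identity near $\hat Z$. Then $u=K(Z-E)$ and
$$\dot u=\dot rK'\hat Z+K\big(-\mathcal A\hat W+\mathcal D_r\hat Z+L\mathcal CE+G\big).$$
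The operator $K\mathcal A=K\mathcal A\Pi_{N_0}$ is bounded. Therefore
$$|u|^2+|\dot u|^2\le C(\|Z\|^2+\|\mathcal AE\|^2+\Upsilon), \tag{11}$$
with $C$ *independent of $N$*. Since $\hat Z=W-E+\mathcal Bu-\mathcal R_N\mathcal Bu$, it follows that
$$\|\Sigma\|^2\le C\eta_N^2(D+\Upsilon),\qquad\eta_N=\|\mathcal R_N\mathcal B\|+\max_{r\in I}\big(\|\mathcal R_N\mathcal D_r\mathcal A^{-1}\|+\|\mathcal R_N\mathcal D_r\mathcal B\|\big), \tag{12}$$
again with $C$ independent of $N$. The operators $\mathcal B$ and $\mathcal A^{-1}$ are compact and $\mathcal D_r$ is affine in $r$, so $\eta_N\to0$.

### 3.4 Local stability result

**Theorem 3.** *There exist $\gamma_1,\gamma_3>0$ with the following property. For every sufficiently large $N$ and every $\varphi$ as above, there exist $\rho,c_1,C_1>0$, independent of the signal $r$, such that*
$$V=\gamma_1\langle\tilde Q(r)^{-1}Z,Z\rangle+\|\mathcal A^{1/2}W\|^2+\gamma_3\|Q(r)^{1/2}E\|^2$$
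*satisfies*
$$c_1(\|\nabla W\|^2+\|\hat Z\|^2)\le V\le C_1(\|\nabla W\|^2+\|\hat Z\|^2). \tag{13}$$
*Moreover, along any strong solution of (3) and (9), at almost every time where $V\le2\rho$,*
$$\dot V\le-2\delta_rV-c_1(V+m)+C_1\dot r^2 . \tag{14}$$

**Proof.** Write $V=\gamma_1V_1+V_2+\gamma_3V_3$. We first work where $\varphi$ is the identity near $\hat Z$, with constants independent of $N$.

Let $P=\tilde Q^{-1}Z\in D(\mathcal A)$. The norms $\|\mathcal AP\|$ and $\|Z\|$ are equivalent, uniformly in $r$. Using (4), $\mathcal C=\mathcal B^*\mathcal A$, and $u=-\tilde L^*(Z-E)$, we find
$$\tfrac12\dot V_1+\delta_rV_1=-\langle\tilde QP,(\mathcal G_r^*+\tilde L\mathcal C)P\rangle+\langle E,\tilde L\mathcal CP\rangle+\langle F,P\rangle-\tfrac12\dot r\langle\tilde S'P,P\rangle .$$
From (10),
$$\begin{aligned}
\tfrac12\dot V_2+\delta_rV_2&=-\|\mathcal AW\|^2+\langle\mathcal AW,\ \delta_rW+\mathcal D_rZ-\mathcal B\dot u+F\rangle,\\
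\tfrac12\dot V_3+\delta_rV_3&=-\langle QE,(\mathcal G_r+L\mathcal C)E\rangle+\langle QE,\Sigma+F-G\rangle+\tfrac12\dot r\langle S'E,E\rangle .
\end{aligned}$$
By (7), (11), (12), and Young's inequality,
$$\begin{aligned}
\dot V_1+2\delta_rV_1&\le-c\|Z\|^2+C(\|\mathcal AE\|^2+\Upsilon),\\
\dot V_2+2\delta_rV_2&\le-\|\mathcal AW\|^2+C(\|Z\|^2+\|\mathcal AE\|^2+\Upsilon),\\
\dot V_3+2\delta_rV_3&\le-c\|\mathcal AE\|^2+C(\eta_N^2D+\Upsilon).
\end{aligned}$$
With these values of $c$ and $C$, take $\gamma_1=(1+C)/c$, then $\gamma_3=(1+C+\gamma_1C)/c$, and then $N$ such that $\gamma_3C\eta_N^2\le1/2$. This gives
$$\dot V+2\delta_rV\le-\tfrac12D+C\Upsilon . \tag{15}$$

From now on $N$ and $\varphi$ are fixed, and constants may depend on them. The upper bound in (13) follows from $|u|\le C\|\hat Z\|$. The lower bound follows from $\hat Z=\Pi_N(Z-E)$ and $\|\Pi_NZ\|^2\le CV_1$. Both hold without any smallness assumption.

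We have $V\le CD$, and (1) gives
$$m\le C\sqrt{VD},\qquad\|F\|\le C\sqrt{VD}+|\dot r| .$$
Since $\|\mathcal O\|\le C\sqrt m$, we also have $\|G\|\le Ca\sqrt m\le Cm$. Hence $\Upsilon\le C(VD+\dot r^2)$ when $V\le1$. Choose $\rho\le1/2$ so small that, for $V\le2\rho$, the map $\varphi$ is the identity near $\hat Z$ and the right side of (15) is at most $-D/4+C\dot r^2$. Since $V+m\le CD$, we obtain (14). ∎

## 4 Design for arbitrary initial conditions

### 4.1 Control strategy

We keep $N$ and $\varphi$ as in Theorem 3 and generate $r$ by feedback. Fix a smooth function $\chi:\mathbb R\to I$ equal to $\mathrm{Ra}$ on $(-\infty,1]$ and to $r_*$ on $[2,\infty)$. We add to (9) the scalar dynamics
$$\dot\sigma=\varepsilon a-h(\sigma),\qquad r=\chi(\sigma). \tag{16}$$
The parameters satisfy $0<\kappa\le\varepsilon\le\min(1,\delta,1/\|\chi'\|_{L^\infty})$. The function $h$ is smooth and, for some $\sigma_0\in(0,1)$,
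$$\begin{aligned}
&h(\sigma)=2\delta\sigma&&\text{if }\sigma\le\sigma_0\text{ or }\sigma\ge4,\\
&0<h(\sigma)\le2\delta\sigma&&\text{if }\sigma>0,\\
&h(\sigma)\le\kappa&&\text{if }\sigma\le3 .
\end{aligned}\tag{17}$$
The controller (9), (16) is a time-invariant system of dimension $N+1$. Its vector field and output map are smooth and globally Lipschitz in $(\hat Z,\sigma,q_0,\dots,q_J)$.

Until the statement of Theorem 8, constants are independent of $\varepsilon,\kappa,h$ and of the solution. We have $\dot{\hat Z}+\delta\hat Z=(\mathcal O+\delta\hat Z)/(1+m)$, and $\varphi$ has compact support. Hence, whatever the measured signal,
$$|\dot r|\le\varepsilon\|\chi'\|_{L^\infty}\le1,\qquad\|\dot{\hat Z}+\delta\hat Z\|+|u|+|\dot u|\le C\sqrt a\le C. \tag{18}$$

### 4.2 Model for stability analysis

Let $\tau=r(1-z)+b\cdot u$, so that $T=\tau+w$. The plant reads
$$\begin{aligned}
&v_t+\mathbb P(v\cdot\nabla v)-\nu\mathbb P\Delta v=\nu\mathbb P(\theta e_3),\\
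&w_t+v\cdot\nabla w-\Delta w=g,\qquad g=-\tau_t-v\cdot\nabla\tau .
\end{aligned}\tag{19}$$
Since $r$ and $u$ are bounded, $\|g\|\le C(|\dot r|+|\dot u|+\|v\|)$.

For locally Lipschitz inputs, a *weak solution* of the plant is understood in the sense of Leray and Hopf. It is a weakly continuous map $W:[0,\infty)\to H$, belonging to $L^2_{\rm loc}([0,\infty);D(\mathcal A^{1/2}))$, that solves (19) weakly and satisfies
$$\begin{aligned}
\|v(t)\|^2+2\nu\int_s^t\|\nabla v\|^2&\le\|v(s)\|^2+2\nu\int_s^t\langle\theta,v_3\rangle,\\
\|w(t)\|^2+2\int_s^t\|\nabla w\|^2&\le\|w(s)\|^2+2\int_s^t\langle g,w\rangle
\end{aligned}\tag{20}$$
for $s=0$ and almost every $s>0$, and for all $t\ge s$. Such times $s$ are called *admissible*. Differential inequalities derived from (20) are meant in this integrated sense, in which Gronwall's lemma remains valid.

We first check that the outputs are defined for weak solutions.

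**Lemma 4.** *For a weak solution of the plant, $Y$ is defined almost everywhere and is locally integrable. For every $s\ge0$ and almost every $t>s$,*
$$|Y(t)|\le C|u(t)|+\frac{C\|w(s)\|}{(t-s)^{3/4}}+C\int_s^t\frac{\omega(t')}{(t-t')^{3/4}}\,dt', \tag{21}$$
*where $\omega=|\dot r|+|\dot u|+\|v\|+\|v\|^{1/2}\|\nabla W\|^{3/2}\in L^{4/3}_{\rm loc}$.*

**Proof.** Let $\mathcal H$ be the projector onto the horizontal modes $\psi_0,\dots,\psi_J$. Since these functions are bounded,
$$\|\mathcal H(v\cdot\nabla w)\|\le C\sup_z\|v(\cdot,z)\|_{L^2(\mathbb T)}\|\nabla w\|\le C\|v\|^{1/2}\|\nabla v\|^{1/2}\|\nabla w\| .$$
Thus $\mathcal Hw$ solves the Dirichlet heat equation with a source of $L^2$ norm at most $C\omega$, and is given by Duhamel's formula. The bound $\|e^{t\Delta}\|_{L^2\to H^{7/4}}\le Ct^{-7/8}$ shows that $\mathcal Hw\in L^1_{\rm loc}([0,\infty);H^{7/4})$. Its normal derivative therefore has a trace, which defines $Y$. By (1), the trace of $\partial_ze^{t\Delta}f$ has norm at most $Ct^{-3/4}\|f\|$. This gives (21). ∎

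A *weak solution of the closed loop* is a triple $X=(W,\hat Z,\sigma)$ such that $(\hat Z,\sigma)$ is locally Lipschitz and solves (9), (16) almost everywhere, and $W$ is a weak solution of the plant for the resulting inputs. We write $\|X\|=\|W\|+\|\hat Z\|+|\sigma|$.

**Lemma 5.** *For every $X(0)\in H\times H_N\times\mathbb R$, the closed loop has a weak solution on $[0,\infty)$.*

**Proof.** Couple the controller with the Galerkin approximation $W^n=(v^n,w^n)\in H_n$ of (19). This is a smooth system of ODEs that satisfies (18), and satisfies (20) with equality. Its solutions are therefore global. On bounded time intervals, $W^n$ is bounded in $L^\infty(H)\cap L^2(D(\mathcal A^{1/2}))$, and the controller states are uniformly Lipschitz. By the usual compactness argument [22, Ch. III], along a subsequence, $W^n$ converges weakly in these spaces, weakly in $H$ at every time, and strongly in $L^2(H)$. The controller states converge uniformly.

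It remains to pass to the limit in the outputs. The Galerkin projector commutes with $\mathcal H$ on the temperature component. The proof of Lemma 4 thus bounds $\mathcal Hw^n$ in $L^1(H^{7/4})$. By interpolation, $\mathcal Hw^n$ converges in $L^1(H^{13/8})$, so $Y^n\to Y$ in $L^1$. Hence the controller equations hold in the limit, and (18) shows that $(\dot r^n,\dot u^n)\to(\dot r,\dot u)$ in $L^2$. Equations (19) follow. So does (20), by lower semicontinuity, for $s=0$ and for every $s$ at which $W^n(s)$ converges strongly. ∎

The next lemma uses the background method; see [5].

**Lemma 6.** *Every weak solution of the closed loop satisfies*
$$\|X(t)\|\le C\big(e^{-\delta t}\|X(0)\|+1\big). \tag{22}$$
*The interval $[-4,4]$ is forward invariant for $\sigma$. With $t_1=\delta^{-1}\ln\max(1,\|X(0)\|)$, we have for all $t\ge t_1$*
$$\|X(t)\|+\int_t^{t+1}\|\nabla W\|^2\le C,\qquad|\sigma(t)|\le4. \tag{23}$$

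**Proof.** The bound on $\hat Z$ follows from (18). If $|\sigma|\ge4$, then $\frac d{dt}|\sigma|\le-\delta|\sigma|$, which proves the claims on $\sigma$.

For $\ell\in(0,1)$, let $\zeta(z)$ be smooth, with $0\le\zeta\le1$, $\zeta(0)=1$, and $\zeta=0$ on $[\ell,1]$. Set $\tilde w=T-\zeta\tau=w+(1-\zeta)\tau$. The function $(1-\zeta)\tau$ vanishes on both plates and is a valid test function in (19). Combining the resulting identity with (20) gives
$$\tfrac12\tfrac d{dt}\|\tilde w\|^2+\|\nabla\tilde w\|^2\le\langle\Delta(\zeta\tau)-\zeta\tau_t,\tilde w\rangle+\langle\zeta\tau v,\nabla\tilde w\rangle .$$
Since $v=0$ at $z=0$, we have $\|\zeta\tau v\|\le C\ell\|\nabla v\|$. Moreover,
$$\langle\theta,v_3\rangle=\langle T,v_3\rangle\le(\|\tilde w\|+C)\|v\|.$$
Let $\Phi=\|\tilde w\|^2+\ell\|v\|^2$ and $\Psi=\|\nabla\tilde w\|^2+\ell\nu\|\nabla v\|^2\ge\delta_*\Phi$. Using (18) and (20), we get
$$\tfrac12\dot\Phi\le-(1-C\sqrt\ell)\Psi+C_\ell\sqrt\Phi ,$$
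where $C$ does not depend on $\ell$. As $\delta<\delta_*$, a small fixed $\ell$ gives $\dot\Phi\le-2\delta\Phi+C$. This proves (22). The integral bound in (23) then follows from (20). ∎

We now show that the signal $a$, which the controller computes, bounds the whole state on average.

**Lemma 7.** *For $s\ge t_1$ and an integer $n\ge1$, write $[f]=\frac1n\int_s^{s+n}f\,dt$. There is a constant $C_2$, independent of $s$ and $n$, such that*
$$\big[\|\nabla W\|^2+\|\hat Z\|^2\big]\le C_2\big([a]^{1/5}+\varepsilon+1/n\big). \tag{24}$$

**Proof.** By (18) and (23), $\omega$ is bounded in $L^{4/3}(t,t+1)$, uniformly for $t\ge t_1$. Applying (21) on each unit interval gives $[|Y|^{5/4}]\le C$. Where $|Y|\le1$ we have $|Y|\le\sqrt{2a}$, and elsewhere $a\ge1/2$. Hölder's inequality therefore gives
$$[|Y|]\le C[a]^{1/5}. \tag{25}$$

Denote horizontal means by a bar. Then $\bar w=\bar\theta$ and
$$\bar w_t-\bar w_{zz}=-\dot r(1-z)-\partial_z\overline{v_3\theta}.$$
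By the proof of Lemma 4, $\bar w\in L^1_{\rm loc}(C^1([0,1]))$ and the right side belongs to $L^1_{\rm loc}(L^2)$. We test with $(1-z)\min(1,z/\ell)$ and let $\ell\to0$. This gives the heat transport balance
$$\frac d{dt}\Big(\langle w,1-z\rangle+\frac r3\Big)=-y_0-\langle\theta,v_3\rangle .$$
Insert it into the first inequality of (20), started from admissible times decreasing to $s$. By (23) and (25),
$$[\|\nabla v\|^2]\le[|y_0|]+C/n\le C\big([a]^{1/5}+1/n\big).$$
The second inequality of (20), together with (18), gives
$$[\|\nabla w\|^2]\le C[\|g\|^2]+C/n\le C\big(\varepsilon^2+[a]+[\|\nabla v\|^2]+1/n\big).$$
Finally, $\hat Z$ is bounded by (23), so $\|\hat Z\|^2\le C\min(1,m)\le Ca$. Adding these estimates proves (24). ∎

### 4.3 Main stability result

**Theorem 8.** *Let $\mathrm{Ra},\nu,\Gamma_1,\Gamma_2>0$, and let $J\ge1$ satisfy $k_{J+1}^4\ge\mathrm{Ra}$. Let $0<\delta<\pi^2\min(1,\nu)$, $0<r_*<\min(\mathrm{Ra},\mathrm{Ra}_c)$, and $\bar u>0$. Let $K,L,N,\varphi$ be as in Section 3. Then $\varepsilon$ and $h$ can be chosen so that the following holds for some $M\ge1$.*

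*For all initial conditions $v(0)\in L^2_{\rm div}$, $T(0)\in L^2(\Omega)$, $\hat Z(0)\in H_N$, and $\sigma(0)\in\mathbb R$, the closed loop (3), (9), (16) has a global weak solution. Every weak solution satisfies*
$$\mathcal E(t)\le Me^{-\delta t}\mathcal E(0),\qquad t\ge0, \tag{26}$$
*where*
$$\mathcal E=\|v\|+\|T-\mathrm{Ra}\,(1-z)\|+\|\hat Z\|+|\sigma| .$$
*At all times, $r(t)\in[r_*,\mathrm{Ra}]$ and $|T(t,x,0)-r(t)|\le\bar u$. For $t\ge M+\delta^{-1}\ln\max(1,\mathcal E(0))$, the solution is strong, $r(t)=\mathrm{Ra}$, and (26) holds with $H^1$ norms on the left side.*

**Proof.** Existence is Lemma 5, and the input bounds follow from (8) and (16). Since $|r-\mathrm{Ra}|+|u|\le C(|\sigma|+\|\hat Z\|)$, the quantities $\mathcal E$ and $\|X\|$ are equivalent.

*Step 1: choice of the parameters.* Let $C_3=C_1\|\chi'\|_{L^\infty}^2$. The constants $\rho,c_1,C_1,C_2,C_3$ do not depend on $\varepsilon,\kappa,h$. Choose an integer $n$, a number $\bar a\in(0,1)$, and then $\varepsilon$ in the range allowed in Section 4.1, such that
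$$\begin{gathered}
C_1C_2(\bar a^{1/5}+\varepsilon+1/n)<\rho,\qquad n\varepsilon\le1,\\
C_3\varepsilon^2<c_1\rho,\qquad(C_3+8)\varepsilon\le\min(1,c_1).
\end{gathered}\tag{27}$$
Set $\kappa=\varepsilon\bar a/2$ and fix $h$ as in (17). From now on constants may depend on these choices, but not on the solution.

We call $s$ a *capture time* if it is admissible, $W(s)\in D(\mathcal A^{1/2})$, $V(s)\le\rho$, and $|\sigma(s)|\le4$.

*Step 2: decay after a capture time $s$.* We use two classical facts on the 3-D Navier–Stokes equations [3, Chs. 9–10], [22, Ch. III]. For a divergence-free initial velocity in $H^1_0$ and a force in $L^\infty(L^2)$, a strong solution exists for a time that depends only on bounds for these data. Any weak solution with the same data that satisfies the energy inequality from the initial time coincides with it.

We apply them to $v$ with the given force $\nu\theta e_3$, which is bounded in $L^2$ by (22). Thus $v$ is strong on some interval $[s,s']$, and belongs to $L^2(s,s';L^\infty)$. With such a drift, the linear equation for $w$ has a unique weak solution, which is strong by the estimate
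$$\tfrac d{dt}\|\nabla w\|^2+\|\Delta w\|^2\le2\|v\|_{L^\infty}^2\|\nabla w\|^2+2\|g\|^2.$$
Equality holds in (20) on $[s,s']$, so all these times are admissible.

By (18) and (27), $C_1\dot r^2<c_1\rho$. Hence (14) prevents $V$ from exceeding $\rho$. The argument can therefore be repeated with a fixed time step. The solution is strong on $[s,\infty)$, with $V\le\rho$ and $|\sigma|\le4$.

We have $\dot r=0$ unless $\sigma\in[1,2]$. On that interval,
$$\dot\sigma^2\le\varepsilon^2a^2+h(\sigma)^2\le\varepsilon\big(m+\sigma h(\sigma)\big).$$
Also, $\frac d{dt}\sigma^2\le8\varepsilon m-2\sigma h(\sigma)$. By (14) and (27), the function $U=V+\sigma^2$ satisfies
$$\dot U\le-(2\delta_r+c_1)V-\sigma h(\sigma).$$
Since $\sigma h(\sigma)\ge c\sigma^2$ and $U(s)\le\rho+16$, the function $U$ is nonincreasing and falls below $\sigma_0^2$ within a time independent of the solution. Afterwards $r=\mathrm{Ra}$ and $\dot U\le-2\delta U$. Therefore
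$$U(t)\le Ce^{-2\delta(t-s)}U(s),\qquad t\ge s. \tag{28}$$

*Step 3: a capture time occurs within a fixed time after $t_1$.* Let $t_2=n\lceil6/(n\kappa)\rceil$. Suppose that $[t_1,t_1+t_*]$ contains no capture time, with $t_*>t_2$. By (23), $V>\rho$ almost everywhere on this interval. By (13), (24), and (27), $[a]>\bar a$ on every window $[s,s+n]$ that it contains.

If $\sigma<3$ throughout such a window, then
$$\sigma(s+n)\ge\sigma(s)+n(\varepsilon\bar a-\kappa)=\sigma(s)+n\kappa.$$
Otherwise $\sigma(s+n)\ge3-n\kappa\ge2$, because $\dot\sigma\ge-\kappa$ whenever $\sigma\le3$. In both cases,
$$\sigma(s+n)\ge\min\big(2,\sigma(s)+n\kappa\big).$$
Since $\sigma\ge-4$, iteration gives $\sigma\ge2$ on $[t_1+t_2,t_1+t_*]$.

On this last interval, $r=r_*$ and $K=L=0$. Thus $u=0$, $\theta=w$, and $g=r_*v_3$. By (2) and (20),
$$\frac12\frac d{dt}\Big(\frac{r_*}\nu\|v\|^2+\|w\|^2\Big)\le-\Big(1-\sqrt{r_*/\mathrm{Ra}_c}\Big)\big(r_*\|\nabla v\|^2+\|\nabla w\|^2\big).$$
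The observer reduces to $\dot{\hat Z}=-(1-a)\Pi_N\mathcal G_{r_*}\hat Z-a\delta\hat Z$. Since $Q(r_*)\hat Z\in H_N$, (7) gives
$$\tfrac d{dt}\langle Q(r_*)\hat Z,\hat Z\rangle\le-c\|\hat Z\|^2.$$
Integrating both inequalities and using (13) and (23), we obtain
$$\rho\,(t_*-t_2)\le\int_{t_1+t_2}^{t_1+t_*}V\le C .$$
Fix $t_*>t_2+C/\rho$. Then every weak solution has a capture time in $[t_1,t_1+t_*]$.

*Step 4: small initial conditions.* Suppose $\|X(0)\|\le1$, so that $t_1=0$. For $t_0\in(0,1]$, set
$$\mathcal N=\sup_{[0,t_0]}\|X\|+\Big(\int_0^{t_0}\|\nabla W\|^2\Big)^{1/2},\qquad\mathcal Y=\int_0^{t_0}\big(|Y|+\|X\|\big).$$
Here $\mathcal N\le C$ by (23), and $\mathcal Y<\infty$ by Lemma 4. The controller satisfies
$$\|\dot{\hat Z}\|+|\dot\sigma|+|\dot r|+|\dot u|\le C(|Y|+\|X\|).$$
Together with (20), this gives $\mathcal N^2\le C(\|X(0)\|^2+\mathcal N\mathcal Y+\mathcal Y^2)$. Hence $\mathcal N\le C(\|X(0)\|+\mathcal Y)$. Integrating (21) with $s=0$ gives
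$$\mathcal Y\le Ct_0^{1/4}(\mathcal N+\mathcal Y+\mathcal N^2)\le Ct_0^{1/4}(\mathcal N+\mathcal Y).$$
These constants do not depend on $t_0$. For a small fixed $t_0$, we conclude that $\mathcal N\le C\|X(0)\|$.

In particular, $U(s)\le C\|X(0)\|^2$ at some admissible time $s\in(0,t_0)$. There is thus $\rho_1\in(0,1]$ such that $s$ is a capture time whenever $\|X(0)\|\le\rho_1$. For such data, (26) follows from the bound on $\mathcal N$ and from (28).

*Step 5: the remaining initial conditions.* Suppose $\|X(0)\|>\rho_1$. Then
$$e^{\delta(t_1+t_*)}\le\rho_1^{-1}e^{\delta t_*}\|X(0)\|. \tag{29}$$
For $t\le t_1+t_*$, this gives $1\le Ce^{-\delta t}\|X(0)\|$, so (26) follows from (22). For $t\ge t_1+t_*$, Step 3, (28), and (29) give $U(t)\le Ce^{-2\delta t}\|X(0)\|^2$. This proves (26).

After the capture time, the solution is strong and $U$ bounds its squared $H^1$ distance to the target, up to a constant. Moreover, $r=\mathrm{Ra}$ as soon as (26) gives $|\sigma|\le1$. Enlarging $M$ yields the last assertion. ∎

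**Remark 9.** If $M\mathcal E(0)\le1$, then $r\equiv\mathrm{Ra}$. The same controller therefore achieves local exponential stabilization with a heating correction of zero horizontal mean, for all $\mathrm{Ra}$ and $\nu$. For large data, the proof does use the mean heating, which may drop to $r_*$ during a finite transient. The level $r_*$ can be arbitrarily close to $\mathrm{Ra}_c$ when $\mathrm{Ra}>\mathrm{Ra}_c$.

**Remark 10.** Uniqueness of weak solutions is neither claimed nor needed, since (26) holds for each of them with the same constant. The proofs apply unchanged to planar convection, where $\mathbb T$ is a circle.

## 5 Illustration

Consider air ($\nu=0.71$) in a cell with $\Gamma_1=\Gamma_2=2$ at $\mathrm{Ra}=10^6$. The wave vectors are $\pi l$ with $l\in\mathbb Z^2$. Those that must be actuated and measured satisfy $0<|l|^2\le101$. Theorem 8 therefore applies with $J=324$ and $\delta=7$. In the planar case, $J=20$ suffices. In general, the smallest allowed $J$ is asymptotic to $\Gamma_1\Gamma_2\sqrt{\mathrm{Ra}}/(4\pi)$ as $\mathrm{Ra}\to\infty$.

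The restriction on the decay rate comes from the plant. For any $A\in\mathbb R$, the shear flow
$$v=\big(Ae^{-\nu\pi^2t}\sin\pi z,\,0,\,0\big),\qquad T=\mathrm{Ra}\,(1-z)$$
solves (3) with the same inputs and outputs as the conduction state. No output feedback can distinguish the two, so none achieves a rate larger than $\nu\pi^2$. The range of rates in Theorem 8 is thus optimal, up to its endpoint, whenever $\nu\le1$. In the example, $\nu\pi^2\approx7.007$.

We report no simulation. The dimension $N$ and the constant $M$ have not been estimated, and they may be very large at high Rayleigh numbers.

## 6 Conclusion

The conduction state of the 3-D Rayleigh–Bénard problem is globally exponentially stabilizable, for all Rayleigh and Prandtl numbers, by a smooth finite-dimensional output feedback with thermal actuation and sensing on one plate. The proof combines the mixed-coordinate observer of [12], a zero-counting verification of the Hautus test, and the detection of convection through the mean heat flux. Two questions remain open: global stabilization with the mean heating held fixed, and containers with side walls, where the separation of variables used in Lemma 1 is unavailable.

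## Appendix A. Proof of Lemma 2

We treat $\mathcal G_r$. The proof for $\mathcal G_r^*$ is identical, and we keep the larger of the two values of $N_0$. We first solve the inequalities
$$\langle(\mathcal A+S)f,f\rangle\ge c\langle\mathcal Af,f\rangle,\qquad\langle(\mathcal A+S)f,\mathcal G_rf\rangle+\gamma|\mathcal Cf|^2\ge c\|\mathcal Af\|^2, \tag{A.1}$$
which are affine in the unknowns $S$ and $\gamma\ge0$.

*A fixed value of $r$.* The operator $\mathcal G=\mathcal G_r$ is a bounded perturbation of $\mathcal A$. It has compact resolvent, and $-\mathcal G$ generates an analytic semigroup. Let $H=H_u\oplus H_s$ be the spectral decomposition in which $H_u\subset D(\mathcal A)$ corresponds to the finitely many nonpositive eigenvalues. Write $f=f_u+f_s$ accordingly. The semigroup decays exponentially on $H_s$. Hence
$$p_s(f,g)=2\int_0^\infty\langle e^{-t\mathcal G}f,e^{-t\mathcal G}g\rangle\,dt$$
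is a bounded nonnegative symmetric form on $H_s$, and $p_s(f,\mathcal Gf)=\|f\|^2$ for $f\in H_s\cap D(\mathcal A)$.

By Lemma 1, the pair $(\mathcal G|_{H_u},\mathcal C|_{H_u})$ is observable. Pole placement, a Lyapunov equation, and Young's inequality give an inner product $p_u$ on $H_u$ and $\gamma_0\ge0$ such that
$$p_u(f,\mathcal Gf)+\gamma_0|\mathcal Cf|^2\ge\|f\|^2,\qquad f\in H_u .$$
Choose $C_0>0$ such that $\langle\mathcal Af,\mathcal Gf\rangle\ge\frac12\|\mathcal Af\|^2-C_0\|f\|^2$ on $D(\mathcal A)$. For $\eta>0$, $f\in D(\mathcal A)$, and $g\in H$, set
$$\mathfrak q(f,g)=\langle\mathcal Af_s,g_s\rangle+C_0\,p_s(f_s,g_s)+\eta\,p_u(f_u,g_u).$$
The map $f\mapsto\mathcal Af_u$ is bounded on $H$. Thus $\mathfrak q(f,g)=\langle(\mathcal A+S)f,g\rangle$ for a bounded symmetric operator $S$, and the first inequality of (A.1) holds. Since $|\mathcal Cf_u|^2\le2|\mathcal Cf|^2+2\|\mathcal B\|^2\|\mathcal Af_s\|^2$, we have
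$$\mathfrak q(f,\mathcal Gf)+2\eta\gamma_0|\mathcal Cf|^2\ge\big(\tfrac12-2\eta\gamma_0\|\mathcal B\|^2\big)\|\mathcal Af_s\|^2+\eta\|f_u\|^2 .$$
A small $\eta$ gives the second inequality of (A.1). For $r=r_*$, Lemma 1 shows that $H_u=\{0\}$, so we can take $\gamma=0$.

The operators $\Pi_nS\Pi_n$ converge strongly to $S$, and $\mathcal A^{-1/2}$ is compact. Hence $\|(\Pi_nS\Pi_n-S)\mathcal A^{-1/2}\|\to0$. After decreasing $c$, we may therefore assume that $S=\Pi_nS\Pi_n$ for some $n$.

*Dependence on $r$.* With a smaller $c$, the same pair $(S,\gamma)$ solves (A.1) on a neighborhood of $r$. If $r\ne r_*$, we choose this neighborhood so that it does not contain $r_*$. Extract a finite cover of $I$ and combine the corresponding pairs with a smooth partition of unity. We obtain smooth maps $S(r)$ and $\gamma(r)$ that solve (A.1) on $I$ with a single constant $c$. They satisfy $\gamma(r_*)=0$, and $S(r)=\Pi_{N_0}S(r)\Pi_{N_0}$ for all large $N_0$.

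*The gain.* The operator $Q=\mathcal A+S$ is invertible and leaves $H_{N_0}$ invariant. Define
$$L(r)=\gamma(r)\,Q(r)^{-1}\mathcal A\,\Pi_{N_0}\mathcal B .$$
Then $L$ takes values in $H_{N_0}$ and $L(r_*)=0$. Since $\mathcal C=\mathcal B^*\mathcal A$,
$$\langle Qf,L\mathcal Cf\rangle=\gamma\langle\mathcal Af,\Pi_{N_0}\mathcal B\,\mathcal Cf\rangle\ge\gamma|\mathcal Cf|^2-\gamma\|\mathcal B\|\,\|\mathcal R_{N_0}\mathcal B\|\,\|\mathcal Af\|^2 .$$
For $N_0$ large enough, the last term is at most $\frac c2\|\mathcal Af\|^2$ for all $r\in I$. Together with (A.1), this proves (7). ∎
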